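\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\bits}{\{0,1\}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\T}{\mathsf T}

\title{Near-Optimal Off-Diagonal Ramsey Graphs and\\ Two Source Dispersers for Arbitrary Constant Entropy Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give explicit two source dispersers in which one output value needs an arbitrarily small constant entropy rate, and the other needs only a constant number of bits of entropy. Specifically, for every $\delta\in(0,1/2]$ we construct a bipartite graph with $N$ vertices on each side that has an edge between any two sets of size $N^\delta$, but contains no $K_{L,L}$ for $L=O(\delta^{-1}\log(1/\delta))$. Adjacency is computable in time $\poly(\log N)$. Any such graph needs $L\ge 1/(2\delta)$, so the bound is optimal up to the logarithmic factor.

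For ordinary graphs, a simpler construction gives the constructive Ramsey bound $R(s,t)\ge t^{(1/2-o(1))s/\log_2 s}$ for large fixed $s$ and $t\to\infty$. The true exponent is $\Theta(s)$. To our knowledge, the best previous explicit exponent was about $\log s/\log\log s$, so this is an exponential improvement. Together with the known diagonal construction, our graphs give $R(s,t)\ge t^{s^{\Omega(1)}}$ constructively for all large $s$ and all $t\ge s$.
\end{abstract}

\section{Introduction}

Extracting randomness from two independent weak sources is closely tied to constructing \emph{Ramsey graphs}. A function $f:\bits^n\times\bits^n\to\bits$ is a \emph{two source extractor} for min-entropy $k$ if it is nearly balanced on every product $A\times A'$ with $|A|,|A'|\ge2^k$. It is a \emph{two source disperser} if it takes both values on every such product. Read as an adjacency matrix, a disperser is a bipartite graph with no large complete or empty subgraph. The two output values need not have the same threshold, and this paper studies the case where the thresholds are very different.

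\begin{definition}
A bipartite graph is \emph{$(s,t)$-Ramsey} if it has no complete $s\times s$ subgraph and no empty $t\times t$ subgraph. A graph is \emph{$(s,t)$-Ramsey} if it has no clique of size $s$ and no independent set of size $t$. A family of graphs with $N$ vertices (on each side, in the bipartite case) is \emph{strongly explicit} if adjacency is computable in time $\poly(\log N)$. It is \emph{weakly explicit} if the whole graph is computable in time $\poly(N)$.
\end{definition}

The Ramsey number $R(s,t)$ is the least $N$ for which no $(s,t)$-Ramsey graph on $N$ vertices exists. All logarithms are base two. We first recall what is known on each side of the connection.

\paragraph{Two source extractors and dispersers.}
The inner product extracts from entropy rate above $1/2$~\cite{CG88}, and Barak et al.~\cite{BKSSW} obtained dispersers for every constant rate. The works of Chattopadhyay and Zuckerman~\cite{CZ19} and Cohen~\cite{Coh16} reached polylogarithmic entropy. Li~\cite{Li23} then reached entropy $O(\log n)$, which gives $(K,K)$-Ramsey graphs with $K=\log^{O(1)}N$. Recently Doron and Goodman~\cite{DG26} achieved negligible error at entropy $n^{1-\Omega(1)}$, while Lewko~\cite{Lew26} and Li~\cite{Li26} achieved exponentially small error at every constant rate. The extractors in~\cite{Li26} are asymptotically optimal for each fixed rate $\delta$, with unspecified constants depending on $\delta$.

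In all of these theorems, both output values are guaranteed only on sets whose size grows with $N$. If one value is allowed sets of size $N^\delta$, a sparse random function supplies the other value on all sets of \emph{constant} size $O(1/\delta)$. This trade-off is the bipartite form of a classical problem in Ramsey theory.

\paragraph{Off-diagonal Ramsey graphs.}
For fixed $s$, Erd\H{o}s and Szekeres~\cite{ES35} proved $R(s,t)=O(t^{s-1})$, and the probabilistic method gives $R(s,t)\ge t^{(s+1)/2-o(1)}$~\cite{Spe77}. So the exponent is linear in $s$. Explicit constructions have been much weaker. Alon~\cite{Alo94} obtained exponent $3/2$ for $s=3$. For large $s$, Alon and Pudl\'ak~\cite{AP01} obtained exponent $\Omega(\sqrt{\log s/\log\log s})$, and Ihringer and Mattheus~\cite{IM26} recently improved this to $(1-o(1))\log s/\log\log s$.

In the language of entropy rates, these bounds bring the independence number down to $N^\delta$ at the price of a clique number that is at least exponential in $1/\delta$. A random graph has clique number $O(1/\delta)$.

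\subsection{Our results}

We close this exponential gap up to a logarithmic factor. Our main theorem is for two sources.

\begin{theorem}\label{main:bip}
For every constant $0<\delta\le1/2$ there is an integer $L=O(\delta^{-1}\log(1/\delta))$ such that, for all sufficiently large $n$, there is a polynomial time computable function $\operatorname{Disp}:\bits^n\times\bits^n\to\bits$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $|A|,|A'|\ge2^{\delta n}$, then $\operatorname{Disp}$ takes the value $1$ on $A\times A'$.
\item If $|A|,|A'|\ge L$, then $\operatorname{Disp}$ takes the value $0$ on $A\times A'$.
\end{enumerate}
The constant in the bound on $L$ is absolute.
\end{theorem}

\begin{remark}
No function achieves $L<1/(2\delta)$ for large $n$. Put $N=2^n$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST54}, property (ii) forces the density of ones to be $O(N^{-1/L})$. A random product of two sets of size $\lceil N^\delta\rceil$ then contains $O(N^{2\delta-1/L})$ ones in expectation, and by (i) this expectation is at least one.
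\end{remark}

For ordinary graphs we have a shorter construction with a good leading constant.

\begin{theorem}\label{main:graph}
There is an absolute constant $c_0$ such that, for all integers $s\ge4$ and $m\ge s^{c_0}$, there is a $K_s$-free graph on $2^{(\lfloor s/2\rfloor-1)m}$ vertices with independence number at most $(2s-2)^m+1$. Adjacency is computable in time $2^{s^{c_0}}\poly(m)$. In particular, for every fixed $s$, strongly explicit graphs show that
\[
R(s,t)=\Omega_s\!\left(t^{(\lfloor s/2\rfloor-1)/\log(2s-2)}\right).
\]
\end{theorem}

We can also let $s$ grow with $t$. The next theorem covers the whole range up to the diagonal, where it uses~\cite{Li23}.

\begin{theorem}\label{main:all}
There are absolute constants $c,c_1,s_0>0$ such that, for all $s_0\le s\le t$, there are weakly explicit $(s,t)$-Ramsey graphs and $(s,t)$-Ramsey bipartite graphs with $N\ge t^{s^c}$. If $\log t\ge s^{c_1}$, one can take $N\ge t^{cs/\log s}$.
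\end{theorem}

\paragraph{What is not proved.}
Our functions are dispersers and are far from balanced. We make no progress on two source extractors with negligible error for polylogarithmic entropy, and we do not improve the diagonal bound of~\cite{Li23}. We also do not know how to remove the logarithmic factor in Theorems~\ref{main:bip} and~\ref{main:graph}.

\subsection{Overview of the techniques}

Let $F=\F_q$ with $q=2^m$, and take $F^a$ as the vertex set. We need to guarantee edges in all large sets and to exclude small complete subgraphs. The first property will hold for \emph{every} choice of coefficients in the construction, by a rank argument. This leaves the coefficients free for the second property, which involves only a bounded number of vertices at a time.

\paragraph{Edges from rank.}
Suppose $B(x,y)$ has rank $r$ over $F$, and join $x$ to $y$ when $B(x,y)=0$. In characteristic two, the indicator of this event is
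\[
1+B^{q-1}=1+B\cdot B^2\cdot B^4\cdots B^{2^{m-1}}.
\]
Squaring does not increase rank, so the indicator has rank at most $r^m+1=q^{\log r}+1$. If $B(x,x)=0$ for all $x$, then on an independent set the indicator is an identity matrix. Hence independent sets have size at most $q^{\log r}+1$. When $r=\poly(a)$, this is entropy rate $O(\log a/a)$.

\paragraph{Cliques from dimension counting.}
A clique of size $s$ has $sa$ coordinates and must satisfy $\binom s2$ equations. For $s>2a+1$ the system is overdetermined, so it should have no solution when $B$ is generic. We show that a family of kernels of rank $O(s)$ is already generic enough. The coefficient vectors that do admit a clique are parametrized by too few variables, so they all lie on one hypersurface defined over $\F_2$. Its degree does not depend on $m$, and therefore we can write down a point off it.

\paragraph{Two sources.}
The rank argument needs a diagonal on which $B$ vanishes, and a product $A\times A'$ of two unrelated sets has none. We create one with a seeded hash function. For a good seed, a lossless condenser maps $A$ and $A'$ to dense subsets of $F^\beta$, where $\beta=O(\log a)$. After a suitable shift the two images share $\Omega_a(q^\beta)$ values. Choosing one preimage of each shared value on each side gives a long list of pairs $(x_u,y_u)$.

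Let $D(x,y)\in F^\beta$ be the shifted difference of the two hash values. It vanishes on $(x_u,y_w)$ exactly when $u=w$. We take $B(x,y)=G(x,y)D(x,y)$, where $G(x,y)$ is a $3\times\beta$ matrix whose entries are generic kernels of low rank. Then $B$ vanishes on the diagonal of the list, so by rank it also vanishes somewhere off the diagonal.

The pairs with $D=0$ form very large complete bipartite graphs, so we must not count them as edges. We declare $(x,y)$ an edge if for \emph{some} seed and shift we have $B=0$ and $D\ne0$. The rank argument produces exactly such a pair. The seed and the shift give each edge two free parameters, against three equations. One equation per edge remains, and the dimension count excludes $K_{L,L}$ as soon as $L>2a$.

\paragraph{Related work and credit.}
Bounding independent sets by rank goes back to Frankl and Wilson~\cite{FW81}. The bound $r^m+1$ is the classical $p$-rank estimate that Blokhuis and Moorhouse~\cite{BM95} applied to polar spaces, and the construction of Ihringer and Mattheus~\cite{IM26}, the closest to Theorem~\ref{main:graph}, also rests on such an estimate.

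Removing cliques by passing to a subset of an orthogonality graph appears in the work of Alon and Szegedy~\cite{AS99} and Pudl\'ak and R\"odl~\cite{PR04}. Chawin and Haviv~\cite{CH24} used \emph{random} subsets of tensor powers to obtain nearly orthogonal sets with an exponent of order $s/\log s$. For fixed $s$ the clique condition in such an argument can be derandomized by conditional expectations in time $N^{O(s)}$, but this gives neither strong explicitness nor the bipartite case.

Generic polynomials were used to exclude bicliques by Blagojevi\'c, Bukh and Karasev~\cite{BBK13} and Bukh~\cite{Buk15}. Choosing coefficients that avoid an annihilating polynomial is a standard device in algebraic complexity~\cite{HS80}. The condenser is that of Guruswami, Umans and Vadhan~\cite{GUV09}. From~\cite{Li26} we take the idea of controlling a two source function through the rank of its matrix, and the use of odd powers in characteristic two. We have not seen the seeded diagonal of Section~\ref{sec:bip} elsewhere.

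\paragraph{Organization of the paper.}
Section~\ref{sec:tools} contains the tools shared by both constructions. Section~\ref{sec:graph} proves Theorem~\ref{main:graph}, Section~\ref{sec:bip} proves Theorem~\ref{main:bip}, and Section~\ref{sec:all} proves Theorem~\ref{main:all}.

\section{Preliminaries and common tools}\label{sec:tools}

Throughout, $q=2^m$ and $F=\F_q=\F_2(\theta)$, where $\theta$ has degree $m$ over $\F_2$. Such a representation can be found deterministically in time $\poly(m)$~\cite{Sho90}. We write $\overline F$ for the algebraic closure of $F$, and $[r]=\{1,\ldots,r\}$.

\subsection{Rank and common zeros}

The \emph{rank} of a kernel $B:X\times Y\to F$ is the least $r$ such that $B(x,y)=\sum_{i=1}^rf_i(x)g_i(y)$ for some functions $f_i,g_i$. This is the rank of its matrix of values. Rank is subadditive under sums and submultiplicative under pointwise products. Since $B^2=\sum_if_i^2g_i^2$, squaring does not increase it.

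\begin{lemma}[A zero off the diagonal]\label{lem:rank}
Let $B_1,\ldots,B_b:X\times Y\to F$ have rank at most $r$. Suppose that all of them vanish on each of the pairs $(x_1,y_1),\ldots,(x_T,y_T)$, where $T>(r^m+1)^b$. Then there are $u\ne w$ such that all of them vanish on $(x_u,y_w)$.
\end{lemma}
\begin{proof}
The kernel $M=\prod_{i=1}^b(1+B_i^{q-1})$ equals one where all $B_i$ vanish, and zero elsewhere. Because $B_i^{q-1}=\prod_{j=0}^{m-1}B_i^{2^j}$, the rank of $M$ is at most $(r^m+1)^b$. If the conclusion failed, $[M(x_u,y_w)]_{u,w}$ would be the $T\times T$ identity matrix.
\end{proof}

\subsection{Interpolation with few features}

Given integers $a,L\ge1$, put $P=aL^2$. For $\xi_1,\ldots,\xi_P\in F$ and $x=(x_0,\ldots,x_{a-1})\in F^a$, define
\begin{equation}\label{eq:features}
\ell_p(x)=\sum_{l=0}^{a-1}x_l\xi_p^{\,l},\qquad
\phi_p(x)=\bigl(1,\ell_p(x),\ldots,\ell_p(x)^{L-1}\bigr)^\T\in F^L .
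\end{equation}
For a list $\mathbf x$ of $L$ points of $F^a$, let $V_p(\mathbf x)$ be the $L\times L$ matrix whose rows are the vectors $\phi_p(x)^\T$ for $x$ in the list.

\begin{lemma}[Simultaneous interpolation]\label{lem:interp}
Suppose that $\xi_1,\ldots,\xi_P$ are distinct, and that each of the lists $\mathbf x,\mathbf y$ consists of $L$ distinct points. Then for some $p\in[P]$, both $V_p(\mathbf x)$ and $V_p(\mathbf y)$ are invertible.
\end{lemma}
\begin{proof}
These are Vandermonde matrices, so it suffices that $\ell_p$ be injective on each list. Two distinct points have the same value under $\ell_p$ for at most $a-1$ indices $p$. Hence at most $2\binom L2(a-1)<P$ indices are excluded.
\end{proof}

\subsection{Explicit points outside a thin set}

\begin{definition}
A \emph{chart} of degree $\Delta$ for $F^v$ is a tuple $(f_1,\ldots,f_v,g)$ of polynomials over $\F_2$ in $v-1$ variables, each of total degree at most $\Delta$. It \emph{covers} the points $(f_1(z)/g(z),\ldots,f_v(z)/g(z))$ with $z\in\overline F^{\,v-1}$ and $g(z)\ne0$. A subset of $F^v$ is \emph{$(J,\Delta)$-thin} if it is covered by $J$ charts of degree $\Delta$.
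\end{definition}

A chart may leave some of its variables unused. For example, the set where two specified coordinates coincide is covered by one chart of degree one.

\begin{lemma}[Avoiding a thin set]\label{lem:thin}
Let $\mathcal B\subseteq F^v$ be $(J,\Delta)$-thin, and put $\Lambda=J(2v\Delta)^{v-1}+1$.
\begin{enumerate}[label=(\roman*)]
\item If $m\ge\Lambda^v$, then $(\theta,\theta^\Lambda,\ldots,\theta^{\Lambda^{v-1}})\notin\mathcal B$.
\item If $q\ge\Lambda$, then a point of $F^v\setminus\mathcal B$ can be computed from the charts in time $\poly(\Lambda^v,m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We look for a nonzero $R\in\F_2[Z_1,\ldots,Z_v]$, of degree less than $\Lambda$ in each variable, such that for every chart
\begin{equation}\label{eq:annihilate}
g^{v\Lambda}R(f_1/g,\ldots,f_v/g)=0.
\end{equation}
The left side is a polynomial in $v-1$ variables of degree at most $v\Lambda\Delta$. It has at most $(2v\Lambda\Delta)^{v-1}$ coefficients, each linear in the coefficients of $R$. So we have at most $J(2v\Delta)^{v-1}\Lambda^{v-1}<\Lambda^v$ homogeneous linear equations in $\Lambda^v$ unknowns, and a nonzero $R$ exists. By~\eqref{eq:annihilate}, it vanishes on $\mathcal B$.

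For (i), the substitution $Z_i=Z^{\Lambda^{i-1}}$ sends distinct monomials of $R$ to distinct powers of $Z$. The result is a nonzero polynomial over $\F_2$ of degree less than $\Lambda^v\le m$, so it does not vanish at $\theta$.

For (ii), find $R$ by Gaussian elimination and fix $S\subseteq F$ of size $\Lambda$. Since every individual degree of $R$ is less than $|S|$, exhaustive search finds a point of $S^v$ at which $R$ is nonzero.
\end{proof}

In both applications, $v$, $\log J$ and $\log\Delta$ are bounded by a fixed polynomial in $a$ and do not depend on $m$. Hence $\Lambda^v\le2^{\poly(a)}$.

\section{Off-diagonal Ramsey graphs}\label{sec:graph}

\subsection{Ingredient: pairwise orthogonal vectors}

On $F^d\times F^d$ use the alternating form
\[
\omega\bigl((z,w),(z',w')\bigr)=z\cdot w'+w\cdot z'.
\]
For $I\subseteq[d]$, let $\sigma_I$ exchange $z_i$ and $w_i$ for every $i\in I$. This map is an involution and preserves $\omega$. The following description of isotropic subspaces is standard.

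\begin{lemma}\label{lem:lagr}
Every set of pairwise $\omega$-orthogonal vectors lies in $\{\sigma_I(z,Sz):z\in F^d\}$ for some $I\subseteq[d]$ and some symmetric matrix $S\in F^{d\times d}$.
\end{lemma}
\begin{proof}
The vectors span a totally isotropic subspace. Extend it to a totally isotropic subspace $U$ of dimension $d$, and let $U_0$ be the projection of $U$ to the first factor. Choose $I_0\subseteq[d]$ such that restriction to $I_0$ is a bijection $U_0\to F^{I_0}$, and put $I=[d]\setminus I_0$.

Suppose $(z,w)\in U$ has $z|_{I_0}=0$ and $w|_I=0$. Then $z=0$, so isotropy gives $w\cdot z'=0$ for every $z'\in U_0$. As $w$ is supported on $I_0$, this forces $w=0$. Thus $\sigma_IU$ projects bijectively to the first factor and has the form $\{(z,Sz):z\in F^d\}$. Isotropy now reads $z\cdot Sz'=Sz\cdot z'$ for all $z,z'$, so $S$ is symmetric.
\end{proof}

\subsection{Construction and proof}

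\begin{construction}[$K_s$-free graph]\label{con:graph}\leavevmode

\noindent\textbf{Fixed setup.} Put $a=\lfloor s/2\rfloor-1$ and $d=s-1$. Use the features~\eqref{eq:features} with $L=s$ and $P=as^2$. The coefficient vector
\[
\lambda=\bigl(\xi_1,\ldots,\xi_P,\ C_1,\ldots,C_P\bigr),\qquad C_p\in F^{2d\times s},
\]
has $v=P(1+2ds)$ coordinates. It is chosen by Lemma~\ref{lem:thin} outside the set in Lemma~\ref{lem:graphthin}.

\noindent\textbf{Input.} Distinct vertices $x,y\in F^a$.

\noindent\textbf{Evaluation.} Compute $\psi(x)$ and $\psi(y)$, where $\psi(x)=\sum_{p=1}^PC_p\phi_p(x)\in F^{2d}$.

\noindent\textbf{Output.} The vertices are adjacent if $\omega(\psi(x),\psi(y))=0$.
\end{construction}

\begin{lemma}\label{lem:graphthin}
The set of $\lambda\in F^v$ for which this graph contains a $K_s$ is $(2^{O(s)},s^{O(1)})$-thin.
\end{lemma}
\begin{proof}
At most $P^2$ charts cover the vectors $\lambda$ in which two of the $\xi_p$ coincide. So assume that the $\xi_p$ are distinct and that $\mathbf x=(x^1,\ldots,x^s)$ is a clique. Write $V_p=V_p(\mathbf x)$. By Lemma~\ref{lem:interp}, some $V_p$ is invertible.

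Let $W$ be the $2d\times s$ matrix with columns $\psi(x^1),\ldots,\psi(x^s)$. Then $W=\sum_{p'}C_{p'}V_{p'}^\T$, and therefore
\begin{equation}\label{eq:graphsolve}
C_p=\Bigl(W+\sum_{p'\ne p}C_{p'}V_{p'}^\T\Bigr)(V_p^\T)^{-1}.
\end{equation}
By Lemma~\ref{lem:lagr}, the columns of $W$ have the form $\sigma_I(z^u,Sz^u)$ for $u\in[s]$, with $S$ symmetric.

Fix $p$ and $I$. Equation~\eqref{eq:graphsolve} expresses $\lambda$ as a rational function over $\F_2$, with denominator $\det V_p$, of the following variables: the $v-2ds$ coordinates of $\lambda$ outside $C_p$, the points $x^u$, the vectors $z^u$, and the upper triangle of $S$. Their number is
\[
(v-2ds)+sa+sd+\frac{d(d+1)}2=v+sa-\frac{s(s-1)}2<v,
\]
because $d=s-1$ and $a<(s-1)/2$. By Cramer's rule all degrees are $s^{O(1)}$. There are $P2^d$ choices of $(p,I)$, which gives the required charts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:graph}]
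We have $v=s^{O(1)}$, and the charts above can be written out in time $2^{\poly(s)}$. For a sufficiently large absolute $c_0$ and $m\ge s^{c_0}$, Lemma~\ref{lem:thin}(ii) finds in time $2^{s^{c_0}}\poly(m)$ a vector $\lambda$ whose graph is $K_s$-free. Given $\lambda$, adjacency takes $\poly(s)$ field operations.

The kernel $\omega(\psi(x),\psi(y))$ has rank at most $2d=2s-2$ and vanishes when $x=y$. By Lemma~\ref{lem:rank} with $b=1$, every set of more than $(2s-2)^m+1$ vertices contains an edge.

For the last assertion, let $t$ be large and choose the largest $m$ with $(2s-2)^m+1<t$. Then $(2s-2)^m=\Omega_s(t)$, and the number of vertices is $2^{am}=((2s-2)^m)^{a/\log(2s-2)}$.
\end{proof}

For fixed $s$ and large $m$, Lemma~\ref{lem:thin}(i) removes the search entirely: the coefficients are fixed powers of $\theta$.

\section{Two source dispersers}\label{sec:bip}

In this section $a$ is a power of two larger than a suitable absolute constant, and $m\ge a$ is odd. Put
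\begin{equation}\label{eq:params}
\beta=16\log a,\qquad \kappa=a^2,\qquad h=q/\kappa,\qquad L=2a+1,\qquad P=aL^2 .
\end{equation}

\subsection{Ingredients: a condenser of bounded degree and a shift}

We use two published results.

\begin{theorem}[{\cite[Theorem~3.3]{GUV09}}]\label{thm:guv}
Let $E\in F[Y]$ be irreducible of degree $a$, and let $h,\beta$ be positive integers. For a polynomial $f\in F[Y]$ of degree less than $a$ and $\rho\in F$, put
\[
\Gamma(f,\rho)=\bigl(\rho,\ f(\rho),\ (f^h\bmod E)(\rho),\ \ldots,\ (f^{h^{\beta-1}}\bmod E)(\rho)\bigr).
\]
Every set $A$ of at most $h^\beta$ such polynomials satisfies
\[
|\Gamma(A\times F)|\ge\bigl(q-(a-1)(h-1)\beta\bigr)|A|.
\]
\end{theorem}

\begin{theorem}[Weil bound, {\cite[Theorem~5.38]{LN97}}]\label{thm:weil}
If $f\in F[Y]$ has odd degree $e$, then
\[
\Bigl|\E_{\tau\in F}(-1)^{\operatorname{Tr}_{F/\F_2}f(\tau)}\Bigr|\le(e-1)q^{-1/2}.
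\]
\end{theorem}

The dimension count requires the condenser to be a polynomial map over $\F_2$ whose degree is independent of $m$. The exponent $h$ is large, but it differs from $q$ by the fixed factor $\kappa$, and this lets us change variables.

Fix an irreducible $E\in\F_2[Y]$ of degree $a$. It remains irreducible over $F$, since $\gcd(a,m)=1$. For $0\le l<a$ and $0\le j<\beta$, let $E_{l,j}=Y^{lh^j}\bmod E\in\F_2[Y]$. Define
\[
H_j(x,\rho)=\sum_{l=0}^{a-1}x_l^{\kappa^{\beta-j}}E_{l,j}(\rho),\qquad
D_j(x,y,\rho,\tau)=H_j(x,\rho)+H_j(y,\rho)+\tau^{2j+1}.
\]
Write $H=(H_j)_{j<\beta}$ and $D=(D_j)_{j<\beta}$. These polynomials have coefficients in $\F_2$ and total degree at most $\kappa^\beta+a=2^{O(\log^2a)}$.

\begin{lemma}[A seeded diagonal]\label{lem:diag}
Let $A,A'\subseteq F^a$ have size at least $q^\beta$. There are $\rho,\tau\in F$, an integer $T\ge q^\beta/(8\kappa^{2\beta})$, and points $x^1,\ldots,x^T\in A$ and $y^1,\ldots,y^T\in A'$ such that
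\[
D(x^u,y^w,\rho,\tau)=0\quad\Longleftrightarrow\quad u=w.
\]
\end{lemma}
\begin{proof}
Associate to $x\in F^a$ the polynomial $f_x=\sum_lx_l^{\kappa^\beta}Y^l$. The map $x\mapsto f_x$ is injective because $\kappa$ is a power of two. Since $h$ is also a power of two, and $\kappa^\beta h^j=\kappa^{\beta-j}q^j$, we have
\[
f_x^{h^j}\bmod E=\sum_lx_l^{\kappa^{\beta-j}q^j}E_{l,j}=\sum_lx_l^{\kappa^{\beta-j}}E_{l,j}.
\]
Hence $\Gamma(f_x,\rho)=(\rho,H(x,\rho))$.

Shrink $A$ and $A'$ to size exactly $h^\beta$. As $\kappa\ge4a\beta$, Theorem~\ref{thm:guv} gives $\E_\rho|H(A,\rho)|\ge\frac34h^\beta$, and likewise for $A'$. So for some $\rho$ the sets $U=H(A,\rho)$ and $U'=H(A',\rho)$ have total size at least $\frac32h^\beta$. Each has size at most $h^\beta$, so each has size at least $\frac12h^\beta$. Their densities $\mu,\mu'$ in $F^\beta$ are thus at least $\gamma:=\frac12\kappa^{-\beta}$.

Put $\zeta(\tau)=(\tau,\tau^3,\ldots,\tau^{2\beta-1})$. A nontrivial additive character of $F^\beta$, evaluated on $\zeta(\tau)$, has the form $(-1)^{\operatorname{Tr}f(\tau)}$ with $f$ of odd degree less than $2\beta$. By Theorem~\ref{thm:weil}, its mean has absolute value at most $2\beta q^{-1/2}$. This is at most $\gamma/2$, since $m\ge a$ and $\log(1/\gamma)=O(\log^2a)$. Fourier expansion, Cauchy--Schwarz and Parseval give
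\[
\Pr_{\tau\in F,\ z\in F^\beta}\bigl[z\in U,\ z+\zeta(\tau)\in U'\bigr]
\ge\mu\mu'-\frac\gamma2\sqrt{\mu\mu'}\ge\frac{\gamma^2}2.
\]
So for some $\tau$ there are $T\ge\gamma^2q^\beta/2$ distinct values $z^u\in U$ with $z^u+\zeta(\tau)\in U'$. Choose $x^u\in A$ with $H(x^u,\rho)=z^u$, and $y^u\in A'$ with $H(y^u,\rho)=z^u+\zeta(\tau)$. Then $D(x^u,y^w,\rho,\tau)=z^u+z^w$, which vanishes exactly when $u=w$.
\end{proof}

\subsection{Construction}

\begin{construction}[Two source disperser]\label{con:bip}\leavevmode

\noindent\textbf{Fixed setup.} Use the parameters~\eqref{eq:params} and the features~\eqref{eq:features}. The coefficient vector $\lambda$ consists of $\xi_1,\ldots,\xi_P$ and matrices $C_{i,j,p}\in F^{L\times L}$ for $i\in[3]$, $0\le j<\beta$ and $p\in[P]$. It has $v=P(1+3\beta L^2)$ coordinates, and is chosen by Lemma~\ref{lem:thin} outside the set in Lemma~\ref{lem:bipthin}.

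\noindent\textbf{Input.} A left vertex $x\in F^a$ and a right vertex $y\in F^a$.

\noindent\textbf{Evaluation.}
\begin{enumerate}
\item Compute the field elements $G_{i,j}(x,y)=\sum_{p=1}^P\phi_p(x)^\T C_{i,j,p}\,\phi_p(y)$.
\item For $i\in[3]$, form the polynomial in $\rho,\tau$
\[
B_i(x,y,\rho,\tau)=\sum_{j=0}^{\beta-1}G_{i,j}(x,y)\,D_j(x,y,\rho,\tau).
\]
\end{enumerate}

\noindent\textbf{Output.} The pair $(x,y)$ is an edge if there are $\rho,\tau\in\overline F$ with
\begin{equation}\label{eq:edge}
B_1=B_2=B_3=0\qquad\text{and}\qquad D\ne0
\end{equation}
at $(x,y,\rho,\tau)$.
\end{construction}

We allow solutions in $\overline F$ so that adjacency can be decided by linear algebra. Lemma~\ref{lem:hit} uses only solutions in $F$, while Lemma~\ref{lem:bipthin} handles all solutions in $\overline F$.

\subsection{Every large product contains an edge}

\begin{lemma}\label{lem:hit}
For every $\lambda\in F^v$ and all $A,A'\subseteq F^a$ of size at least $q^\beta$, there is an edge in $A\times A'$.
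\end{lemma}
\begin{proof}
Take $\rho,\tau\in F$ and the $T$ pairs $(x^u,y^u)$ from Lemma~\ref{lem:diag}. With $\rho,\tau$ fixed, each $D_j$ is a function of $x$ plus a function of $y$, so it has rank at most two. Each $G_{i,j}$ has rank at most $PL$. Hence each $B_i$ has rank at most
\[
r=2\beta PL=32a(2a+1)^3\log a\le a^5 .
\]
All three $B_i$ vanish on $(x^u,y^u)$, because $D$ does. Moreover
\[
(r^m+1)^3\le8a^{15m}=8q^{15\log a}<\frac{q^{16\log a}}{8\kappa^{2\beta}}\le T.
\]
The strict inequality says $m\log a>6+64\log^2a$, which holds since $m\ge a$.

By Lemma~\ref{lem:rank}, all three $B_i$ vanish on some pair $(x^u,y^w)$ with $u\ne w$. By Lemma~\ref{lem:diag}, $D$ is nonzero on this pair. It therefore satisfies~\eqref{eq:edge}.
\end{proof}

\subsection{Excluding complete subgraphs}

\begin{lemma}\label{lem:bipthin}
The set of $\lambda\in F^v$ for which the graph contains a complete $L\times L$ subgraph is $(2^{O(a^3)},2^{O(\log^2a)})$-thin.
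\end{lemma}
\begin{proof}
As before, $P^2$ charts handle repetitions among the $\xi_p$. Assume that the $\xi_p$ are distinct, and that the lists $\mathbf x=(x^1,\ldots,x^L)$ and $\mathbf y=(y^1,\ldots,y^L)$ span a complete subgraph. Write $V_p=V_p(\mathbf x)$ and $V'_p=V_p(\mathbf y)$. By Lemma~\ref{lem:interp}, there is a $p$ for which both are invertible.

\smallskip\noindent\emph{Step 1: recover one block of coefficients from the kernel values.}
Let $W_{i,j}$ be the $L\times L$ matrix with entries $G_{i,j}(x^u,y^w)$. Then $W_{i,j}=\sum_{p'}V_{p'}C_{i,j,p'}(V'_{p'})^\T$, so
\begin{equation}\label{eq:bipsolve}
C_{i,j,p}=V_p^{-1}\Bigl(W_{i,j}+\sum_{p'\ne p}V_{p'}C_{i,j,p'}(V'_{p'})^\T\Bigr)\bigl((V'_p)^\T\bigr)^{-1}.
\end{equation}

\smallskip\noindent\emph{Step 2: each edge determines three kernel values.}
For every $(u,w)\in[L]^2$, choose $\rho_{uw},\tau_{uw}\in\overline F$ satisfying~\eqref{eq:edge}. Abbreviate $D_j^{uw}=D_j(x^u,y^w,\rho_{uw},\tau_{uw})$, and choose an index $j(u,w)$ with $D^{uw}_{j(u,w)}\ne0$. For $i\in[3]$, the equation $B_i=0$ gives
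\begin{equation}\label{eq:edgesolve}
W_{i,j(u,w)}(u,w)=\frac1{D^{uw}_{j(u,w)}}\sum_{j\ne j(u,w)}D_j^{uw}\,W_{i,j}(u,w).
\end{equation}
This expresses $3L^2$ different entries of the matrices $W_{i,j}$ in terms of the other entries, the vertices, and the parameters $\rho_{uw},\tau_{uw}$.

\smallskip\noindent\emph{Step 3: count the variables.}
Fix $p$ and the function $j(\cdot,\cdot)$, and substitute~\eqref{eq:edgesolve} into~\eqref{eq:bipsolve}. This writes $\lambda$ as a rational function over $\F_2$ of the following variables:
\begin{itemize}
\item the $v-3\beta L^2$ coordinates of $\lambda$ outside the matrices $C_{i,j,p}$;
\item the $2La$ coordinates of $\mathbf x$ and $\mathbf y$;
\item the $2L^2$ parameters $\rho_{uw},\tau_{uw}$;
\item the remaining $3\beta L^2-3L^2$ entries of the matrices $W_{i,j}$.
\end{itemize}
Their number is $v+2La-L^2=v-L<v$. A common denominator is
\[
\det V_p\cdot\det V'_p\cdot\prod_{u,w}D^{uw}_{j(u,w)},
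\]
and it is nonzero at the point under consideration. The numerators and this denominator have degree at most $\poly(a)\cdot(\kappa^\beta+a)=2^{O(\log^2a)}$. Finally, there are $P\beta^{L^2}=2^{O(a^3)}$ choices of $p$ and $j(\cdot,\cdot)$.
\end{proof}

\subsection{Explicitness and proof of the main theorem}

\begin{proposition}\label{prop:bip}
There are absolute constants $a_0,c_2\ge1$ such that, for every power of two $a\ge a_0$ and every odd $m\ge a^{c_2}$, there is a $(2a+1,\,2^{16m\log a})$-Ramsey bipartite graph with $2^{am}$ vertices on each side. Adjacency is computable in time $2^{a^{c_2}}\poly(m)$.
\end{proposition}
\begin{proof}
The polynomials $E_{l,j}$ are computed by repeated squaring in time $\poly(a,m)$. Since $v=\poly(a)$, the charts of Lemma~\ref{lem:bipthin} can then be written out in time $2^{\poly(a)}$. For $c_2$ large enough, Lemma~\ref{lem:thin}(ii) finds, within the stated time, a vector $\lambda$ whose graph has no complete $L\times L$ subgraph. By Lemma~\ref{lem:hit}, this graph has no empty $q^\beta\times q^\beta$ subgraph.

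It remains to decide~\eqref{eq:edge} for given $x,y$. By the Nullstellensatz, a solution exists exactly when, for some $j$, the ideal
\[
(B_1,\ B_2,\ B_3,\ 1+zD_j)\subseteq F[\rho,\tau,z]
\]
does not contain $1$. The generators have degree at most $\Delta_0=2^{O(\log^2a)}$ in three variables. By the effective Nullstellensatz~\cite{Kol88}, if $1$ lies in the ideal then it has a representation of degree $\Delta_0^{O(1)}$. The test is therefore a linear system over $F$ of size $\Delta_0^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:bip}]
Let $a$ be the least power of two with $a\ge a_0$ and $32(\log a)/a\le\delta$. Then $a=O(\delta^{-1}\log(1/\delta))$. Let $m$ be the least odd integer with $am\ge n$. For sufficiently large $n$ we have $a^{c_2}\le m\le2n/a$, and hence $16m\log a\le\delta n$.

Pad each $n$-bit input with zeros to $am$ bits, and let $\operatorname{Disp}$ be the adjacency function of the graph in Proposition~\ref{prop:bip}. Both Ramsey properties pass to induced subgraphs, so (i) and (ii) hold with $L=2a+1$. The running time is $2^{\poly(1/\delta)}\poly(n)$.
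\end{proof}

\section{Growing clique size}\label{sec:all}

Near the diagonal we use the following result.

\begin{theorem}[\cite{Li23}]\label{thm:li}
There is an absolute constant $C\ge1$ such that, for every sufficiently large $n$, there is a strongly explicit $(n^C,n^C)$-Ramsey bipartite graph with $2^n$ vertices on each side.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main:all}]
We first treat bipartite graphs. Put $c_1=c_2+1$.

Suppose that $a$ is a sufficiently large power of two with $2a+1\le s$ and $\log t\ge a^{c_1}$. Let $m$ be the largest odd integer with $16m\log a\le\log t$. Then $m\ge\log t/(32\log a)\ge a^{c_2}$, so Proposition~\ref{prop:bip} gives an $(s,t)$-Ramsey bipartite graph with
\begin{equation}\label{eq:size}
\log N=am\ge\frac a{32\log a}\,\log t .
\end{equation}
Since $2^{a^{c_2}}\le2^m\le N$, the whole graph is computable in time $\poly(N)$.

If $\log t\ge s^{c_1}$, take the largest power of two $a$ with $2a+1\le s$. Then~\eqref{eq:size} gives $N\ge t^{\Omega(s/\log s)}$, which is the second assertion.

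For the first assertion there are two cases. If $\log t>s^{1/(2C)}$, take the largest power of two $a\le s^{1/(2Cc_1)}$. Then~\eqref{eq:size} gives $N\ge t^{s^{\Omega(1)}}$. If $\log t\le s^{1/(2C)}$, apply Theorem~\ref{thm:li} with $n=\lfloor s^{1/C}\rfloor$. The graph is $(s,t)$-Ramsey because $n^C\le s\le t$, and $\log N=n\ge\frac12s^{1/(2C)}\log t$.

For ordinary graphs, start with an $(\lfloor s/2\rfloor,\lfloor t/2\rfloor)$-Ramsey bipartite graph and identify both sides with $[N]$. Join $x<y$ when $(x,y)$ is an edge of the bipartite graph. The lower and upper halves of a clique of size $s$ would span a forbidden complete subgraph. The two halves of an independent set of size $t$ would span a forbidden empty subgraph. Decreasing $c$ and increasing $s_0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Alo94} N. Alon. Explicit Ramsey graphs and orthonormal labelings. \emph{Electron. J. Combin.} 1, R12, 1994.
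\bibitem{AP01} N. Alon and P. Pudl\'ak. Constructive lower bounds for off-diagonal Ramsey numbers. \emph{Israel J. Math.} 122, 2001.
\bibitem{AS99} N. Alon and M. Szegedy. Large sets of nearly orthogonal vectors. \emph{Graphs Combin.} 15, 1999.
\bibitem{BKSSW} B. Barak, G. Kindler, R. Shaltiel, B. Sudakov, and A. Wigderson. Simulating independence: new constructions of condensers, Ramsey graphs, dispersers, and extractors. \emph{J. ACM} 57, 2010.
\bibitem{BBK13} P. Blagojevi\'c, B. Bukh, and R. Karasev. Tur\'an numbers for $K_{s,t}$-free graphs: topological obstructions and algebraic constructions. \emph{Israel J. Math.} 197, 2013.
\bibitem{BM95} A. Blokhuis and G. E. Moorhouse. Some $p$-ranks related to orthogonal spaces. \emph{J. Algebraic Combin.} 4, 1995.
\bibitem{Buk15} B. Bukh. Random algebraic construction of extremal graphs. \emph{Bull. London Math. Soc.} 47, 2015.
\bibitem{CZ19} E. Chattopadhyay and D. Zuckerman. Explicit two-source extractors and resilient functions. \emph{Ann. of Math.} 189, 2019.
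\bibitem{CH24} D. Chawin and I. Haviv. Nearly orthogonal sets over finite fields. \emph{SoCG}, 2024.
\bibitem{CG88} B. Chor and O. Goldreich. Unbiased bits from sources of weak randomness and probabilistic communication complexity. \emph{SIAM J. Comput.} 17, 1988.
\bibitem{Coh16} G. Cohen. Two-source dispersers for polylogarithmic entropy and improved Ramsey graphs. \emph{STOC}, 2016.
\bibitem{DG26} D. Doron and J. Goodman. Low-error extractors. arXiv:2612.49346.
\bibitem{ES35} P. Erd\H{o}s and G. Szekeres. A combinatorial problem in geometry. \emph{Compositio Math.} 2, 1935.
\bibitem{FW81} P. Frankl and R. M. Wilson. Intersection theorems with geometric consequences. \emph{Combinatorica} 1, 1981.
\bibitem{GUV09} V. Guruswami, C. Umans, and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM} 56, 2009.
\bibitem{HS80} J. Heintz and M. Sieveking. Lower bounds for polynomials with algebraic coefficients. \emph{Theoret. Comput. Sci.} 11, 1980.
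\bibitem{IM26} F. Ihringer and S. Mattheus. An improved algebraic construction for Ramsey numbers. Preprint, 2026.
\bibitem{Kol88} J. Koll\'ar. Sharp effective Nullstellensatz. \emph{J. Amer. Math. Soc.} 1, 1988.
\bibitem{KST54} T. K\H{o}v\'ari, V. T. S\'os, and P. Tur\'an. On a problem of K. Zarankiewicz. \emph{Colloq. Math.} 3, 1954.
\bibitem{Lew26} M. Lewko. The Vinogradov system in finite fields and two-source extractors with arbitrarily small min-entropy rate. arXiv:2611.34837.
\bibitem{Li23} X. Li. Two source extractors for asymptotically optimal entropy, and (many) more. \emph{FOCS}, 2023.
\bibitem{Li26} X. Li. Asymptotically optimal two source extractors for arbitrary constant entropy rate. arXiv:2611.32086.
\bibitem{LN97} R. Lidl and H. Niederreiter. \emph{Finite Fields}. Cambridge University Press, second edition, 1997.
\bibitem{PR04} P. Pudl\'ak and V. R\"odl. Pseudorandom sets and explicit constructions of Ramsey graphs. \emph{Quaderni di Matematica} 13, 2004.
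\bibitem{Sho90} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.} 54, 1990.
\bibitem{Spe77} J. Spencer. Asymptotic lower bounds for Ramsey functions. \emph{Discrete Math.} 20, 1977.
\end{thebibliography}
\end{document}
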